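\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathbb G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title{Exact decompositions of hypergraphs into cycle factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Joos, K\"uhn, and Sch\"ulke showed that almost all edges of a vertex-regular $k$-uniform hypergraph on $n$ vertices with minimum codegree at least $(1/2+o(1))n$ can be covered by edge-disjoint tight Hamilton cycles. We prove that for $k\geq4$ all edges can be covered, provided that $k$ divides the degree. This confirms a conjecture of Cheng, Glock, and Lane for every $k\geq4$, and the constant $1/2$ is optimal.

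For $k=3$, where the conjecture is known to fail, we determine exactly which of these hypergraphs have a decomposition. In particular, at most one Hamilton cycle is ever lost, and none is lost if the minimum codegree exceeds $2n/3-2$. Our results extend to arbitrary lists of cycle factors of large girth, and to all regular hypergraphs in which any two codegree neighbourhoods share linearly many vertices.
\end{abstract}
\maketitle

\section{Introduction}

Which graphs can be partitioned into Hamilton cycles? Walecki showed that complete graphs of odd order can. Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT} proved the same for every large regular graph on $n$ vertices whose degree is even and at least $n/2$. For regular graphs, then, Dirac's condition for one Hamilton cycle already forces a decomposition. We study the same question for $k$-uniform hypergraphs, or \emph{$k$-graphs}, with $k\geq3$.

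A \emph{(tight) cycle} has at least $k+1$ cyclically ordered vertices, and its edges are the sets of $k$ consecutive vertices. A \emph{cycle factor} for a $k$-graph $H$ on $n$ vertices is a vertex-disjoint union of cycles with $n$ vertices in total. Its \emph{girth} is the least number of vertices in one of these cycles. We write $\delta(H)$ for the minimum \emph{codegree}, that is, the least number of edges containing a given $(k-1)$-set. We call $H$ \emph{$d$-regular} if each vertex lies in exactly $d$ edges. A union of $r$ edge-disjoint cycle factors is $kr$-regular.

R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS06,RRS08} proved that $\delta(H)\geq(1/2+o(1))n$ forces a Hamilton cycle. Under this condition, Joos, K\"uhn, and Sch\"ulke~\cite{JKS} found $(1-o(1))r$ edge-disjoint Hamilton cycles in every $kr$-regular $H$. Cheng, Glock, and Lane~\cite{CGL} showed that regular $k$-graphs with this codegree and with $k\mid n$ decompose into perfect matchings. They conjectured~\cite[Conjecture~47]{CGL} that the $kr$-regular ones decompose into Hamilton cycles.

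Hamilton decompositions of large complete $k$-graphs, conjectured by Bailey and Stevens~\cite{BS}, were obtained only very recently. They are due to Lang, Piga, and Sanhueza-Matamala~\cite{LPS}, who also report independent work of Keevash and Staden, and to Fan and Lu~\cite{FL}. The result of Fan and Lu is the closest to ours. It decomposes $kr$-regular $k$-graphs with $\delta(H)\geq(1-\eps)n$, for some small $\eps=\eps(k)>0$, into any $r$ cycle factors of girth at least $k+2$. Adapting a construction of Piga and Sanhueza-Matamala~\cite{PS}, they also disproved the conjecture for $k=3$: there are arbitrarily large $3r$-regular $3$-graphs with $\delta(H)=2n/3-3$ and no decomposition into cycles~\cite[Proposition~1.5]{FL}. We show that $k=3$ is the only exception.

\begin{theorem}\label{thm:dirac}
For all $k\geq3$ and $\eps>0$, there exist $L,n_0$ with the following property. Let $H$ be a $kr$-regular $k$-graph on $n\geq n_0$ vertices with $\delta(H)\geq(1/2+\eps)n$, and let $F_1,\dots,F_r$ be cycle factors of girth at least $L$. If $k\geq4$, or if $k=3$ and $\delta(H)>2n/3-2$, then $H$ decomposes into copies of $F_1,\dots,F_r$. In any case, $H$ contains edge-disjoint copies of $F_1,\dots,F_{r-1}$.
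\end{theorem}

For $k\geq4$, this is new even if one only asks for a decomposition into cycles of unspecified lengths. For that problem, Lo, Piga, and Sanhueza-Matamala~\cite{LoPS} require codegree $(2/3+o(1))n$, although they do not assume regularity.

We deduce Theorem~\ref{thm:dirac} from a result in the more general setting of~\cite{JKS}. Let $N_H(S)$ be the set of vertices that extend the $(k-1)$-set $S$ to an edge. Then $H$ is \emph{$\eta$-intersecting} if $|N_H(S)\cap N_H(S')|\geq\eta n$ for all $(k-1)$-sets $S,S'$. It is \emph{$\rho$-almost $d$-regular} if all vertex degrees are $(1\pm\rho)d$. The main theorem of~\cite{JKS} reads as follows.

\begin{theorem}[{\cite[Theorem~1.3]{JKS}}]\label{thm:JKS}
Given $k$ and $\eta,\eps>0$, there are $L,n_0$ and $\rho>0$ such that any $(1-\eps)d/k$ cycle factors of girth at least $L$ have edge-disjoint copies in any $\eta$-intersecting $\rho$-almost $d$-regular $k$-graph on $n\geq n_0$ vertices.
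\end{theorem}

Call a $3$-graph \emph{balanced} if one can choose a vertex in each edge, its \emph{centre}, so that the following holds for all distinct vertices $x,y$: among the edges containing $x$ and $y$, the number with centre $x$ and the number with centre $y$ are congruent modulo $3$. Taking middle vertices as centres shows that every edge-disjoint union of cycles is balanced. Our main result says that there is no further obstruction.

\begin{theorem}\label{thm:main}
For all $k\geq3$ and $\eta>0$, there exist $L,n_0$ with the following property. Let $H$ be an $\eta$-intersecting $kr$-regular $k$-graph on $n\geq n_0$ vertices, and let $F_1,\dots,F_r$ be cycle factors of girth at least $L$.
\begin{enumerate}
\item If $k\geq4$, or if $k=3$ and $H$ is balanced, then $H$ decomposes into copies of $F_1,\dots,F_r$.
\item In any case, $H$ contains edge-disjoint copies of $F_1,\dots,F_{r-1}$.
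\end{enumerate}
\end{theorem}

For almost regular $k$-graphs, we obtain Theorem~\ref{thm:JKS} with a loss that is linear in $\rho$ and a girth bound that does not depend on the loss.

\begin{cor}\label{cor:almost}
For all $k\geq3$ and $\eta>0$, there exist $C,L$ such that the following holds for all $\rho\in(0,1/C]$ and all sufficiently large $n$. Every $\eta$-intersecting $\rho$-almost $d$-regular $k$-graph on $n$ vertices contains edge-disjoint copies of any $\lfloor(1-C\rho)d/k\rfloor$ cycle factors of girth at least $L$.
\end{cor}

Finally, neither the constant $1/2$ nor regularity can be relaxed in Theorem~\ref{thm:dirac}. Let $\reg_k(H)$ be the largest multiple $d$ of $k$ such that $H$ has a spanning $d$-regular subgraph. If $\delta(H)\geq(1/2+o(1))n$, then $H$ has $(1-o(1))\reg_k(H)/k$ edge-disjoint Hamilton cycles~\cite{JKS}. For graphs, K\"uhn, Lapinskas, and Osthus~\cite{KLO} conjectured that no error term is needed; see~\cite{Opt} for the recent solution. Hypergraphs behave differently.

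\begin{prop}\label{prop:sharp}
Let $k\geq4$.
\begin{enumerate}
\item For every $\eps>0$ and all large $n$, there is a regular $k$-graph $H$ on $n$ vertices, of degree divisible by $k$ and with $\delta(H)\geq(1/2-\eps)n$, that has no decomposition into cycles.
\item For some $\eps>0$ and all large $n$, there is a $k$-graph $H$ on $n$ vertices with $\delta(H)\geq(1/2+\eps)n$ that has at most $\reg_k(H)/k-\eps n^{k-2}$ edge-disjoint cycle factors.
\end{enumerate}
\end{prop}

We prove Theorem~\ref{thm:main}(i) in Section~\ref{sec:main} and the remaining results in Section~\ref{sec:rest}.

\section{Proof sketch of Theorem~\ref{thm:main}}

We think of $i\in[r]$ as a colour. We first reserve a sparse subgraph $R$ of $H$ and build an \emph{edge absorber} for it. This is a sparse graph $A$ together with a list of \emph{frames}, each of which prescribes the ends and the vertex set of a short path. Whenever $G\subseteq R$ has a certain degree sequence, $A\cup G$ decomposes into paths that fit the frames. Since the frames are fixed, they can be built into the cycle factors before $G$ is known.

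We then cover almost all other edges by paths, using the random walks and hypergraph matchings of~\cite{JKS}. Edges of $R$ are used to incorporate the uncovered edges and vertices and to close the cycles. Regularity forces the unused part of $R$ to have the right degrees, so the edge absorber completes the decomposition.

The absorber is built from \emph{transformers} of bounded size. Each of them can take in any graph on a given bounded vertex set with given vertex degrees. This is where $k=3$ differs from $k\geq4$: Lemma~\ref{lem:orient} shows that the vertex degrees are the only invariant for $k\geq4$, while for $k=3$ there is one more, which lives modulo $3$. We join the transformers along expanders, so that they can pass degrees to one another by an integer flow.

Several ideas have precedents. Transformers go back to Barber, K\"uhn, Lo, and Osthus~\cite{BKLO}, and absorbers for all divisible subgraphs of a sparse reserve to Delcourt and Postle~\cite{DP}. Sparse generating sets modulo an integer appear in Keevash's work~\cite{Kee}. Recording the ends of trails on ordered $(k-1)$-sets is as in~\cite{PS,LoPS}. Our vertex absorbers are those of~\cite{RRS06,RRS08}, and our expanders play the role of Montgomery's robustly matchable graphs~\cite{Mon}.

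\section{Preliminaries}

\subsection{Notation}
Throughout, $k\geq3$ and $V$ is a set of $n$ vertices. We identify $k$-graphs with their edge sets, write $S+x$ for $S\cup\{x\}$, and write $\Delta(G)$ for the maximum codegree. We say that $G$ is $\eta$-intersecting \emph{in $Y$} if any two $(k-1)$-subsets of $V$ have at least $\eta n$ common neighbours in $Y$. The \emph{degree} of a vertex under an edge weighting is the total weight of the edges containing it. Hierarchies of constants are read from right to left. Constants implicit in $O(\cdot)$, $\Omega(\cdot)$, and $\Theta(\cdot)$ may depend on $k$ and $\eta$, and on any parameter shown as a subscript.

A \emph{tuple} is a sequence of $k-1$ distinct vertices. A \emph{path} is a sequence of at least $k-1$ distinct vertices, and its edges are the sets of $k$ consecutive vertices. It runs \emph{from} its first \emph{to} its last tuple. These are its \emph{end tuples}, and its other vertices are \emph{inner}. A \emph{walk} is defined likewise, except that vertices may repeat as long as any $k$ consecutive ones are distinct. An \emph{$x$-absorber} is a path $a_1\dots a_{2k-2}$ such that $a_1\dots a_{k-1}xa_k\dots a_{2k-2}$ is a path as well. When we embed an absorber, we embed the edges of both paths.

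A family of subsets of $V$, possibly with repetitions, is \emph{$p$-sparse} if each set $S$ with $0\leq|S|\leq k-1$ lies in at most $pn^{k-|S|}$ of its members. A $k$-graph $G$ with $\Delta(G)\leq pn$ is $p$-sparse. Conversely, $\Delta(G)\leq Mpn$ if every edge of $G$ lies in a member of a $p$-sparse family of sets of size at most $M$.

\subsection{Greedy embeddings}
Besides Chernoff's inequality, we use the following consequence of Freedman's inequality~\cite{Fre}. If indicator variables are revealed one at a time and their conditional expectations always sum to at most $m$, then their sum is at least $2m$ with probability at most $e^{-m/6}$.

A \emph{task} consists of a colour, two sets $U,U'\subseteq V$ called \emph{anchors}, a set of $q\geq1$ formal vertices, and a $k$-graph. Each edge of this $k$-graph consists of at least one formal vertex and a subset of one anchor. A \emph{solution} replaces the formal vertices by distinct vertices of $V\setminus(U\cup U')$, the \emph{new vertices}. Anchors that we do not specify are empty, and colours that we do not specify are distinct.

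\begin{lemma}\label{lem:greedy}
Suppose $1/n\ll p\ll1/K\ll\alpha,1/M,1/k$. Consider tasks with $|U|,|U'|,q\leq M$, each with a set of at least $\alpha n^q$ admissible solutions. Suppose that the anchors form a $p$-sparse family and that each colour has at most $pn$ tasks. Then we can choose an admissible solution for every task such that
\begin{enumerate}
\item different tasks use disjoint sets of edges;
\item tasks of the same colour have disjoint sets of new vertices;
\item the sets $U\cup N$ and $U'\cup N$, where $N$ is the set of new vertices of the task, form a $Kp$-sparse family.
\end{enumerate}
\end{lemma}

\begin{proof}
Treat the tasks in turn, and stop if the sets produced so far violate (iii). Until then, the used edges have maximum codegree at most $2MKpn$. So (i) and (ii) exclude at most $((3M)^k2MKp+M^2p)n^q\leq\alpha n^q/2$ solutions of the next task. Choose one of the other admissible solutions uniformly at random.

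Fix $S$ with $|S|\leq k-1$. For an anchor $U$, the conditional probability of $S\subseteq U\cup N$ is at most $2\alpha^{-1}M^kn^{-|S\setminus U|}$. Grouping the anchors by $S\cap U$, we see that these bounds sum to at most $2^{k+1}\alpha^{-1}M^kpn^{k-|S|}\leq Kpn^{k-|S|}/4$. Apply Freedman's inequality to the first and the second anchors separately. A union bound over $S$ shows that with high probability we never stop.
\end{proof}

\subsection{A generic intersecting $k$-graph}
Given a finite set $U$ of \emph{roots}, we define a countable $k$-graph $\GG=\GG(U)$. Start with $U$, with $k-1$ further vertices, and with no edges. Then alternate the following two steps forever.
\begin{itemize}
\item For every two $(k-1)$-sets $S,S'$ of present vertices, possibly equal, add a new vertex $z$ and the edges $S+z$ and $S'+z$.
\item For each present non-root $z$ in turn, add a \emph{clone} $z'$, with the edges $e-z+z'$ for all current edges $e\ni z$.
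\end{itemize}
No edge lies inside $U$. We call a vertex \emph{fresh} if it is chosen outside $U$ and outside any finite set specified before. Any two $(k-1)$-sets have a fresh common neighbour, and every non-root has a fresh clone with respect to any finite set of edges.

\begin{lemma}\label{lem:count}
For every $\eta>0$ and every finite $T\subseteq\GG(U)$ with vertex set consisting of $U$ and $q$ non-roots, there is $\alpha>0$ such that the following holds for large $n$. If $G$ is $\eta$-intersecting in $Y$, then every injection $U\to V$ extends to at least $\alpha n^q$ embeddings of $T$ into $G$ that map all non-roots into $Y$.
\end{lemma}

\begin{proof}
The assertion passes to subgraphs, so we may follow the construction of $\GG$ one vertex at a time. A vertex added in at most two edges has at least $\eta n/2$ possible images. Now suppose that $T$ has $\alpha n^q$ embeddings and we clone $z$. If an embedding $\varphi$ of $T-z$ has $c_\varphi$ extensions to $T$, then the new graph has $\sum_\varphi c_\varphi(c_\varphi-1)\geq\alpha^2n^{q+1}-n^q$ embeddings, by the Cauchy--Schwarz inequality.
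\end{proof}

The connecting argument in the next lemma is of the kind used in~\cite{JK}.

\begin{lemma}\label{lem:connect}
In $\GG$, every vertex $x$ has an $x$-absorber on fresh vertices. For all disjoint tuples $s,t$ and every $\lambda\geq k^2$, there is a path from $s$ to $t$ with exactly $\lambda$ inner vertices, all of them fresh.
\end{lemma}

\begin{proof}
Choose the vertices $a_1,\dots,a_{2k-2}$ of the absorber in this order. Each of them has to complete at most two edges.

For the path, extend $s$ by $\lambda-k(k-1)$ fresh vertices to a path ending in a tuple $s_0$. Extend $t$ backwards by a fresh tuple $s_{k-1}$. Let $s_j$ agree with $s_{k-1}$ in the first $j$ positions and with $s_0$ in the others, and let $z_j$ be a fresh common neighbour of $s_{j-1}$ and $s_j$. Then $s_0z_1s_1\dots z_{k-1}s_{k-1}$ is a walk, so we have a walk from $s$ to $t$ of the right length. Replace repeated vertices by fresh clones, one occurrence at a time.
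\end{proof}

Lemmas~\ref{lem:count} and~\ref{lem:connect} supply the admissible solutions whenever we embed absorbers or connecting paths by Lemma~\ref{lem:greedy}. The anchors of a connecting path are its two end tuples.

\subsection{Matchings and flows}
We need the following weighted form of a theorem of Ehard, Glock, and Joos~\cite{EGJ}.

\begin{theorem}[{\cite[Corollary~3.6]{JKS}}]\label{thm:nibble}
Suppose $1/c\ll\beta,1/h$, and let $\zeta=\beta/(200(h+1)^2)$. Let the edges of an $h$-graph have weights in $[1/c,1]$. Suppose that the weight at each vertex is at most $1$, the weight at each pair of vertices is at most $c^{-\beta}$, and the total weight is at most $\exp(c^{\zeta^2})$. Let $\mathcal E$ be a family of at most $\exp(c^{\zeta^2})$ edge sets, each of weight at least $c^\beta$. Then there is a matching $\mathcal M$ such that, for every $E\in\mathcal E$, the size of $\mathcal M\cap E$ is $1\pm c^{-\zeta}$ times the weight of $E$.
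\end{theorem}

\begin{lemma}\label{lem:flow}
Every finite set $N$ carries a loopless directed multigraph of maximum degree $O(1)$ with the following property. For every $f\colon N\to\mathbb Z$ with $|f|\leq k$ and $\sum f=0$, there is a set of arcs in which the outdegree minus the indegree of each $v$ is $f(v)$.
\end{lemma}

\begin{proof}
Take an expander on $N$ of bounded degree, in which every $X\subseteq N$ sends at least $c\min\{|X|,|N\setminus X|\}$ edges to its complement, where $c>0$ is an absolute constant. Replace each edge by $\lceil k/c\rceil$ arcs in each direction. Then at least $\sum_{v\in X}f(v)$ arcs leave each set $X$, and the integral max-flow min-cut theorem applies.
\end{proof}

\subsection{Adjusting degrees}
The first lemma uses the weight shifting of~\cite[Lemma~3.8]{JKS}.

\begin{lemma}\label{lem:frac}
Let $G$ be $\eta$-intersecting in $Y$, with $n$ large. Every $\xi\colon Y\to[-1,1]$ is the degree function of a real weighting of $G[Y]$ with weights of absolute value $O(n^{1-k})$.
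\end{lemma}

\begin{proof}
As $G[Y]$ has $\Omega(n^k)$ edges, subtracting a constant weighting reduces the problem to the case $\sum\xi=0$ and $|\xi|=O(1)$. For each ordered pair $(x,y)$ of distinct vertices of $Y$, there are $\Omega(n^{k-1})$ sets $S\subseteq Y$ with $S+x,S+y\in G$. Divide $\xi(x)/|Y|$ equally among them, adding each share to $S+x$ and subtracting it from $S+y$. The resulting degree function is $\xi$. Each edge is changed $O(n)$ times, each time by $O(n^{-k})$.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose $1/n\ll\gamma\ll\alpha,1/k$. Let $G'\subseteq G$ be $k$-graphs on $V$ such that, for all distinct $x,y$, at least $\alpha n^{k-1}$ sets $S$ satisfy $S+x\in G'$ and $S+y\in G-G'$. Let $d\colon V\to\mathbb Z$ satisfy $k\mid\sum d$ and $|d-d_{G'}|\leq\gamma n^{k-1}$. Then some $G''\subseteq G$ has degree function $d$ and $\Delta(G'\triangle G'')\leq\gamma^{1/2}n$.
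\end{lemma}

\begin{proof}
By Lemma~\ref{lem:greedy}, we can add or delete an $O_\alpha(\gamma)$-sparse set of edges so that the number of edges becomes $\sum d/k$. The errors in the degrees are now $O_\alpha(\gamma)n^{k-1}$ and sum to zero. Pair each unit of excess, at $x$ say, with a unit of deficiency, at $y$ say. For each pair, we seek a set $S$ as in the statement such that neither $S+x$ nor $S+y$ was changed. Choose these sets by Lemma~\ref{lem:greedy}, with anchors $\{x\}$ and $\{y\}$, and replace each $S+x$ by $S+y$.
\end{proof}

\subsection{Balanced $3$-graphs}\label{sec:bal}
Let $\sC$ be the vector space over $\mathbb F_3$ generated by the symbols $xy$, for distinct vertices $x,y$, subject to $yx=-xy$. Let $\sZ$ be the kernel of the linear map $xy\mapsto y-x$. This is the cycle space of the complete graph, and it is spanned by the triangles $xy+yz+zx$. For a $3$-graph $G$, let $\sB(G)$ be the span of the triangles that correspond to edges of $G$.

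A $k$-graph is \emph{centred} if each edge has a distinguished vertex, its centre. For $k=3$, the \emph{chain} of an edge $xyz$ with centre $y$ is $yx+yz$, and $\chi(G)\in\sC$ denotes the sum of the chains of all edges of $G$. So $G$ is balanced if and only if $\chi(G)=0$ for some choice of centres.

Moving the centre of $xyz$ from $y$ to $z$ or to $x$ adds $xy+yz+zx$ or its negative. Hence the possible values of $\chi(G)$ form a coset of $\sB(G)$, and $G$ is balanced if and only if $\chi(G)\in\sB(G)$ for an arbitrary choice of centres. The chain of $xyz$ is mapped to $x+y+z$, so $\chi(G)\in\sZ$ if all degrees are divisible by $3$.

\begin{lemma}\label{lem:hom}
Suppose $1/n\ll\gamma,\eta$, and let $H$ be an $\eta$-intersecting $3$-graph on $V$.
\begin{enumerate}
\item Some $R\subseteq H$ satisfies $\Delta(R)\leq\gamma n$ and $\sB(R)=\sB(H)$.
\item Modulo $\sB(H)$, every element of $\sZ$ equals $\sum_{j\in[t]}(x_ja_j+a_jx_{j+1})$ for some distinct vertices $x_1,a_1,\dots,x_t,a_t$, where $x_{t+1}=x_1$ and $2\leq t=O_\gamma(\log^2n)$.
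\end{enumerate}
\end{lemma}

\begin{proof}
Keeping each edge with probability $\gamma/2$, we find an $(\eta\gamma^2/8)$-intersecting $G\subseteq H$ with $\Delta(G)\leq3\gamma n/4$. A random choice gives a set $Q$ of $O_\gamma(\log n)$ vertices that meets all sets $N_G(S)\cap N_G(S')$.

Given a closed walk $y_1\dots y_t$ in the complete graph, choose $a_j\in N_G(y_jy_{j+1})$ and then $x_j\in N_G(a_{j-1}y_j)\cap N_G(y_ja_j)$. Modulo $\sB(G)$, the walk equals $y_1a_1\dots y_ta_t$, and hence also $x_1a_1\dots x_ta_t$. We may choose all $a_j$ and $x_j$ in $Q$. So every class of $\sZ/\sB(G)$ has a representative supported on $Q$, and this quotient has dimension at most $|Q|^2$. Adding at most $|Q|^2$ edges of $H$ to $G$ gives (i).

A representative supported on $Q$ is a sum of at most $|Q|^2$ triangles through one vertex. It is therefore given by a closed walk of length between $2$ and $3|Q|^2$. Repeating the replacement above with distinct vertices gives (ii).
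\end{proof}

\section{Approximate decomposition into paths}

The next proposition covers almost all edges by coloured paths when each colour has its own set of available vertices.

\begin{prop}\label{prop:paths}
Suppose $1/n\ll1/\ell,\sigma\ll\eta,1/k$. Let $H'\subseteq G$ be $\eta$-intersecting $k$-graphs on $V$. Let $V_1,\dots,V_r\subseteq V$ have size at least $(1-\sigma)n$, and suppose that each vertex $v$ lies in $r_v\geq(1-\sigma)r$ of them. Let $w\colon G\to[1/3,1]$ equal $1$ on $H'$ and give each $v$ degree $kr_v$. Then there are edge-disjoint collections $\mathcal P_1,\dots,\mathcal P_r$, where $\mathcal P_i$ consists of vertex-disjoint $\ell$-vertex paths in $G[V_i]$, such that
\begin{enumerate}
\item each $X_i=V_i\setminus V(\mathcal P_i)$ has size at most $n/\ell$, and each vertex lies in at most $r/\ell$ of these sets;
\item the uncovered edges of $H'$ have maximum codegree at most $kn/\ell$;
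\item the end tuples of all the paths form a $(3/\ell)$-sparse family.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $r=\Theta(n^{k-1})$. We first split $w$ among the colours. Divide the weight of each edge $e$ equally among the at least $(1-k\sigma)r$ colours $i$ with $e\subseteq V_i$. In colour $i$, a vertex $v\in V_i$ then has degree $k-\xi_i(v)$, where $|\xi_i(v)|=O(\sigma)$ and $\sum_{i\colon v\in V_i}\xi_i(v)=0$.

For $i<j$, Lemma~\ref{lem:frac} gives a weighting of $G[V_i\cap V_j]$ with degrees $(\xi_i(v)-\xi_j(v))/r_v$ and weights $O(\sigma/r^2)$. Add it to colour $i$ and subtract it from colour $j$. We obtain weightings $\omega_i\colon G[V_i]\to[1/(4r),2/r]$ with sum $w$ such that each $v\in V_i$ has degree exactly $k$ under $\omega_i$.

Put $m=\ell-k+1$ and $\omega_i(S)=\sum_{e\supseteq S}\omega_i(e)$. For a walk $P=v_1\dots v_\ell$ in $G[V_i]$ with edges $e_1,\dots,e_m$, let $S_j=\{v_{j+1},\dots,v_{j+k-1}\}$ and
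\[
x(i,P)=\frac1{k!\,\ell}\cdot\frac{\omega_i(e_1)\cdots\omega_i(e_m)}{\omega_i(S_1)\cdots\omega_i(S_{m-1})}=\Theta_\ell(n^{1-\ell}).
\]
Summing over the last or the first vertex repeatedly, we see that the walks in which $e_j$ is a given edge $e$, in a given order, have total weight $\omega_i(e)/(k!\,\ell)$. Hence those with a given vertex of $V_i$ in a given position have total weight $1/\ell$. Discarding the walks that are not paths changes these totals by a factor $1-O_\ell(1/n)$.

Form a $(2\ell-k+2)$-graph with one edge of weight $x(i,P)$ for each path $P$ in $G[V_i]$. This edge consists of the pairs $(i,v)$ with $v\in V(P)$, the edges of $P$, and one private vertex. The weight at each vertex is at most $1$. Counting paths shows that the weight at each pair of vertices is $O_\ell(1/n)$. Apply Theorem~\ref{thm:nibble} with $c=n^\ell$ and $\beta=1/(2\ell)$ to the following sets of pairs $(i,P)$, whose weights we list up to a factor $1-o(1)$:
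\begin{itemize}
\item those with a given $i$, of weight $|V_i|/\ell$;
\item those in which $P$ contains a given vertex $v$, of weight $r_v$;
\item those in which $e_j$ contains $S$ and lies in $G^*$, for given $j\in[m]$, $G^*\in\{H',G\}$, and a given $(k-1)$-set $S$, of weight $\sum_{S\subseteq e\in G^*}w(e)/\ell$.
\end{itemize}
The resulting matching defines $\mathcal P_1,\dots,\mathcal P_r$. The first two kinds of sets give (i). The third kind with $G^*=H'$ shows that a fraction $(1-o(1))m/\ell$ of the edges of $H'$ containing $S$ is covered, which gives (ii). With $G^*=G$ and $j\in\{1,m\}$, it gives (iii).
\end{proof}

\section{Ingredients for absorption}

The \emph{value} $\val(B)$ of a finite centred $k$-graph $B$ is its vector of vertex degrees if $k\geq4$. For $k=3$, it is the pair consisting of this vector and $\chi(B)$. Statements about chains below are to be ignored for $k\geq4$.

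\subsection{Reorienting edges}
Fix $\GG=\GG(U)$, and consider the free abelian group with one generator $[s]$ for each tuple $s$ of vertices of $\GG$. An \emph{orientation} of a $k$-graph orders each of its edges. The \emph{boundary} of an ordered edge is
\[
\partial(v_1\dots v_k)=[v_2\dots v_k]-[v_1\dots v_{k-1}].
\]
We call $v_1\dots v_{k-1}$ its \emph{tail} and $v_2\dots v_k$ its \emph{head}. The boundary of an oriented graph is the sum of the boundaries of its edges.

A finite $X\subseteq\GG$ \emph{realises} $\lambda$ if it has two orientations whose boundaries differ by $\lambda$. Let $\Lambda$ be the set of all $\lambda$ that can be realised while avoiding any prescribed finite set of edges. Taking edge-disjoint unions shows that $\Lambda$ is a group, and we write $\equiv$ for congruence modulo $\Lambda$. For the same reason,
\begin{equation}\label{eq:fresh}
\text{$\lambda\equiv0$ if every finite set of edges is avoided by a graph realising some $\lambda'\equiv\lambda$.}
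\end{equation}

\begin{lemma}\label{lem:orient}
Let $B,B'$ be centred $k$-graphs on $U$ with the same value. Orient them arbitrarily, but with the centres in the middle if $k=3$. Then $\partial B\equiv\partial B'$.
\end{lemma}

\begin{proof}
Fix distinct vertices $x,y$ of $\GG$. Let $u$ be a sequence of $k-2$ distinct vertices other than $x,y$. For $i\in[k-1]$, let $D_i(u)=[s_x]-[s_y]$, where $s_x$ and $s_y$ arise from $u$ by inserting $x$ and $y$, respectively, in position $i$. Put $D_0=D_k=0$ and $D=D_{k-1}$.

Call $S=\{s_1,\dots,s_{k-1}\}$ \emph{common} if $S+x$ and $S+y$ are edges of $\GG$. Order these two edges by inserting $x$ and $y$ in position $i\in[k]$ of $s_1\dots s_{k-1}$. Their boundaries then differ by
\begin{equation}\label{eq:wire}
D_{i-1}(s_2\dots s_{k-1})-D_i(s_1\dots s_{k-2}).
\end{equation}
So these two edges realise the difference of any two expressions~\eqref{eq:wire}, for any orderings of $S$. Taking $i=k$, they realise $D(u)-D(u')$ for any two sequences $u,u'$ of $k-2$ vertices of $S$. Since $u+z$ is common for some fresh $z$, the class of $D(u)$ depends only on the set underlying $u$.

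Next we claim that
\begin{equation}\label{eq:swap}
D(u)\equiv D(u-v+z)\quad\text{if $v\in u$, the set $u+z$ is common, and $z\notin U$.}
\end{equation}
Let $u_0=u-v$. Choose a fresh $w$ such that $u_0+z+w$ is common. Then choose a fresh clone $z'$ of $z$, so that $u+z'$ and $u_0+z'+w$ are common. The sets $u+z'$, $u_0+z'+w$, and $u_0+z+w$ give six edges, each containing $w$ or $z'$. Up to congruence, they realise
\[
\bigl(D(u)-D(u_0+z')\bigr)+\bigl(D(u_0+z')-D(u_0+w)\bigr)+\bigl(D(u_0+w)-D(u_0+z)\bigr).
\]
Thus~\eqref{eq:swap} follows from~\eqref{eq:fresh}.

We now show by downward induction on $i$ that
\begin{equation}\label{eq:Di}
D_i(u)\equiv(k-i)D(u)\quad\text{for all $u$ and $0\leq i\leq k-1$.}
\end{equation}
The case $i=k-1$ is trivial. Suppose that it holds for some $i\geq1$. Choose a fresh $z$ such that $u+z$ is common, and let $u'=zu_1\dots u_{k-3}$. Using positions $i$ and $k$ in~\eqref{eq:wire} for the sequence $zu$, we realise $D_{i-1}(u)-D_i(u')-D(u)$. By induction and~\eqref{eq:swap}, we have $D_i(u')\equiv(k-i)D(u)$. So~\eqref{eq:fresh} gives~\eqref{eq:Di} for $i-1$. Note that the case $i=0$ says $kD(u)\equiv0$.

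\emph{The case $k=3$.} By~\eqref{eq:Di}, we have $[xv]-[yv]\equiv2([vx]-[vy])$ and $3([vx]-[vy])\equiv0$ for all distinct $v,x,y$. It follows that all vectors $[xy]+[yx]$ lie in one class $c_2$ and all vectors $3[xy]$ lie in one class $c_3$. Clearly $3c_2=2c_3$.

The map $[xy]\mapsto xy\in\sC$ sends $\partial B-\partial B'$ to $\chi(B)-\chi(B')=0$. So $\partial B-\partial B'$ is an integer combination of vectors of these two kinds, and its class is $ac_2+bc_3$ for some integers $a,b$. Its coefficients sum to zero, so $2a+3b=0$. Hence the class is a multiple of $3c_2-2c_3=0$.

\emph{The case $k\geq4$.} For a tuple $s$ in which $v$ is immediately followed by $x$, let $\bar s$ arise by exchanging these two vertices. We claim that the class $\sigma(v,x)$ of $[s]-[\bar s]$ depends only on $v$ and $x$.

Let $u$ be a sequence of $k-2$ distinct vertices in which $v$ is immediately followed by $x$. For $a,b\notin u$, put $f(a)=[au]-[a\bar u]$ and $g(b)=[ub]-[\bar ub]$. If $u+a+b$ is an edge, then it realises $\pm(g(b)-f(a))$. For arbitrary $a,b\notin u$, choose fresh $z,z'$ such that $u+a+z$, $u+z+z'$, and $u+z'+b$ are edges. These realise
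\[
(g(z)-f(a))+(f(z')-g(z))+(g(b)-f(z'))=g(b)-f(a).
\]
So $f(a)\equiv g(b)$. We may therefore drop an entry other than $v,x$ from one end of $s$ and add any entry at the other end. In this way we can move $vx$ to the end of the tuple and then to the front, followed by $k-3$ prescribed fresh vertices. This proves the claim.

Now let $v$ be the $i$-th entry of a sequence $u$ avoiding $x,y$. By~\eqref{eq:Di},
\[
-D(u)\equiv D_{i+1}(u)-D_i(u)\equiv\sigma(v,x)-\sigma(v,y).
\]
Thus $D(u)\equiv D(u')$ whenever $u$ and $u'$ share a vertex. Since $k-2\geq2$, the class of $D(u)$ does not depend on $u$ at all. Call it $D^{xy}$.

By definition, $D^{yx}=-D^{xy}$ and $D^{xy}+D^{yz}=D^{xz}$. Fix a vertex $x_0$, and put $a(x_0)=0$ and $a(x)=D^{xx_0}$ for $x\neq x_0$. Then $D^{xy}=a(x)-a(y)$ and $ka(x)=0$. By~\eqref{eq:Di}, the class of $[v_1\dots v_{k-1}]-\sum_i(k-i)a(v_i)$ is unchanged when one entry is replaced, so it is the same for all tuples. Consequently
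\[
\partial(v_1\dots v_k)\equiv-(k-1)a(v_1)+a(v_2)+\dots+a(v_k)=a(v_1)+\dots+a(v_k).
\]
So the class of $\partial B$ is $\sum_vd_B(v)a(v)$, which depends only on $\val(B)$.
\end{proof}

\subsection{Transformers}
A \emph{frame} $(W,s,t)$ consists of a vertex set $W$ and two disjoint tuples $s,t$ in $W$. A path \emph{fills} the frame if it runs from $s$ to $t$ and has vertex set $W$.

\begin{lemma}\label{lem:trans}
Let $\mathcal B$ be a non-empty family of centred $k$-graphs on $U$, all of the same value. Then there are a finite $T\subseteq\GG(U)$ with $U\subseteq V(T)$, a frame $(V(T),s,t)$, and an integer $m\geq1$ such that, for every $B\in\mathcal B$, the graph $T\cup B$ decomposes into $m$ paths that fill this frame.
\end{lemma}

\begin{proof}
\emph{Equalising the boundaries.} Orient the members of $\mathcal B$ as in Lemma~\ref{lem:orient}, and fix $B_0\in\mathcal B$. That lemma gives edge-disjoint graphs $X_B\subseteq\GG$ with orientations $X_B^+,X_B^-$ such that $\partial X_B^+-\partial X_B^-=\partial B-\partial B_0$. Let $X$ be their union. Given $B$, orient $B\cup X$ using $X_B^-$ and all $X_{B'}^+$ with $B'\neq B$. The boundary is then $\partial B_0+\sum_{B'\in\mathcal B}\partial X_{B'}^+$. This does not depend on $B$, and we write it as $\sum_\pi\beta(\pi)[\pi]$.

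\emph{Equalising the ends.} Let $W_0\supseteq U\cup V(X)$ be a finite set of at least $k$ vertices, let $s,o$ be disjoint fresh tuples, and let $M$ be large. For each tuple $\pi$ in $W_0$, use Lemma~\ref{lem:connect} to take $M$ paths from $s$ to $\pi$ and $M+\beta(\pi)$ paths from $\pi$ to $o$. Each of these paths has its own fresh inner vertices. Let $T_0$ be the union of $X$ and these paths.

Given $B$, extend each ordered edge of $B\cup X$ by a path from $s$ to its tail and a path from its head to $o$, using no path twice. Since $\beta(\pi)$ is the number of heads minus the number of tails at $\pi$, equally many paths into $\pi$ and out of $\pi$ remain. Concatenate them in pairs. Thus $T_0\cup B$ decomposes into $m$ paths from $s$ to $o$, where $m$ is $M$ times the number of tuples in $W_0$.

Let $Z$ consist of $W_0$ and the inner vertices of the added paths. An inner vertex of a path lies in exactly $k$ of its edges. So each $x\in Z$ lies on $m_x=d_{T_0\cup B}(x)/k$ of the $m$ paths, and this number does not depend on $B$.

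\emph{Equalising the vertex sets.} Let $x\in Z$. We construct a fresh tuple $o'$, a set $I$ of fresh vertices, and $m$ edge-disjoint paths from $o$ to $o'$. Of these, $m_x$ will have inner vertex set $I$, and the others will have inner vertex set $I+x$.

By Lemma~\ref{lem:connect}, there is a cycle $c_1\dots c_h$ with $c_1\dots c_{k-1}=o$ whose other vertices are fresh and include an $x$-absorber as a subpath. Let $q$ be large. Clone each $c_j$ exactly $q$ times, and each of $c_k,\dots,c_{2k-2}$ once more. We do this one vertex at a time, always with respect to all edges obtained so far, including those through $x$. This yields a complete blow-up of the cycle and the absorber. Let $o'$ consist of the additional clones of $c_k,\dots,c_{2k-2}$, and let $I$ consist of the other $hq$ clones.

Each of the $m$ paths starts with $o$, follows the pattern $c_k\dots c_hc_1\dots c_{k-1}$ exactly $q$ times, and ends with $o'$. It uses the $q$ clones of each $c_j$ in a uniformly random order, independently for all $j$ and all paths. In $m-m_x$ of the paths, we insert $x$ into the first copy of the absorber.

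Consider two of the paths. Each has $O_h(q)$ edges inside $I$, and two given such edges coincide with probability at most $q^{-k}$. Each has $O(1)$ further edges. These all meet $I$, so two given ones coincide with probability at most $1/q$. As $k\geq3$, the paths are edge-disjoint with probability $1-O_{h,m}(1/q)>0$.

Carry out this construction for every $x\in Z$ in turn, each time starting from the tuple $o'$ of the previous round. Let $t$ be the final tuple, and let $T$ be the union of $T_0$ and all these paths, with vertex set including $W_0$. Given $B$, continue each of the $m$ paths from $s$ to $o$ through all rounds. In the round of $x$, continue it by a path containing $x$ exactly if it did not contain $x$ originally. All resulting paths have vertex set $V(T)$.
\end{proof}

\subsection{Building the edge absorber}
We introduce formal \emph{tokens}. For each vertex $y$, there is a \emph{loop} $\theta_y$. Its value has degree vector $k\one_y$ and chain $0$. For each pair $\{x,y\}$, there is a \emph{link} $\theta_{yx}=-\theta_{xy}$. Its value has degree vector $\one_x-\one_y$ and chain $yx$. Let $U_\theta$ be the set of indices of a token $\theta$. For an edge $e$ with centre $y$, put
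\[
\tau(e)=\theta_y+\sum_{x\in e-y}\theta_{yx}.
\]
Extend $\tau$ and $\val$ additively. Then $\val(\tau(B))=\val(B)$ for every centred $k$-graph $B$.

\begin{lemma}\label{lem:wire}
For each token $\theta$, there are edge-disjoint finite centred graphs $W^+,W^-\subseteq\GG(U_\theta)$ with $\val(W^+)-\val(W^-)=\val(\theta)$.
\end{lemma}

\begin{proof}
Call a value \emph{attainable} if it is such a difference for some $W^+,W^-$ avoiding any prescribed finite set of edges. The attainable values form a group.

Given distinct vertices $y,b,x$, choose a set $S$, consisting of $b$ and $k-2$ fresh vertices, such that $S+x$ and $S+y$ are edges. Centre both at $b$. This shows that the value $\langle y,b,x\rangle$ with degree vector $\one_x-\one_y$ and chain $yb+bx$ is attainable. For $k\geq4$, it equals $\val(\theta_{yx})$. For $k=3$, we have
\[
\val(\theta_{yx})=2\langle y,b,x\rangle+\langle b,x,y\rangle+\langle x,y,b\rangle.
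\]
Finally, let $e$ be an edge with centre $y$ whose other vertices are fresh. Then $\val(\theta_y)=\val(e)-\sum_{x\in e-y}\val(\theta_{yx})$.
\end{proof}

We call $(W^+,W^-)$ a \emph{$\theta$-wire}.

\begin{prop}\label{prop:absorber}
Suppose $1/n\ll p\ll\eta,1/k$. Let $H$ be an $\eta$-intersecting $k$-graph on $V$, let $R\subseteq H$ satisfy $\Delta(R)\leq pn$, and let $R_0\subseteq R$ be centred. Then there are $A\subseteq H-R$ and a list of frames, whose vertex sets have size $O(1)$ and form an $O(p)$-sparse family, with the following property. For every centred $G\subseteq R$ with $\val(G)=\val(R_0)$, the graph $A\cup G$ decomposes into paths, one filling each frame.
\end{prop}

\begin{proof}
\emph{Nodes and charges.} We define a set of \emph{nodes} $\nu$, each with a vertex set $U_\nu$. Given $G$, each node will receive a \emph{charge}, which is an integer combination of tokens. Fix $w\in V$. The nodes are as follows.
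\begin{enumerate}[label=(\alph*)]
\item For each $e\in R$, there is a node with vertex set $e$. Its charge is $\tau(G\cap\{e\})-\tau(R_0\cap\{e\})$.
\item If $k\geq4$, then for each pair $\{x,y\}\subseteq V-w$ there is a node with vertex set $\{w,x,y\}$. Its charge is $j(\theta_{wx}+\theta_{xy}+\theta_{yw})$ for some $0\leq j<k$.
\item For each pair $\{x,y\}\subseteq V$, there are $\lceil pn^{k-2}\rceil$ nodes with vertex set $\{x,y\}$. Each has charge $0$ or $\pm(k\theta_{yx}+\theta_y-\theta_x)$.
\end{enumerate}
The sets $U_\nu$ form an $O(p)$-sparse family. For (b), this holds because $n^{3-j}\leq pn^{k-j}$ when $k\geq4$. The charges in (b) and (c) have value zero, and all coefficients of charges have absolute value at most $k$.

We claim that for every $G$ as in the statement, the charges can be chosen to sum to zero. The charges in (a) sum to $\tau(G)-\tau(R_0)$. This has value zero, and each link has a coefficient of absolute value at most $2pn^{k-2}$ in it. If $k=3$, then the link coefficients are divisible by $3$, because $\chi(G)=\chi(R_0)$. If $k\geq4$, choose the charges in (b) so that all links avoiding $w$ have total coefficient divisible by $k$. Since the degree at each $x\neq w$ is zero, the coefficient of $\theta_{wx}$ is then divisible by $k$ as well.

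In both cases, the link coefficients are now multiples of $k$ of absolute value at most $3pn^{k-2}$. We cancel them with the charges in (c). What remains is a combination of loops of value zero, and so it is zero. This proves the claim.

\emph{Wires.} For each token $\theta$, let $\Gamma_\theta$ be the multigraph given by Lemma~\ref{lem:flow} on the set of nodes $\nu$ with $U_\theta\subseteq U_\nu$. The union of all $\Gamma_\theta$ has maximum degree $O(1)$, so its arcs split into $O(1)$ matchings.

For each arc of each $\Gamma_\theta$, we embed a $\theta$-wire in $H-R$, and we add its vertices to the sets $U_\nu$ of both ends of the arc. We treat one matching at a time. Each time we apply Lemmas~\ref{lem:count} and~\ref{lem:greedy}, with the current sets of the two ends as anchors, in the graph of edges of $H-R$ not used so far. Throughout, the sets $U_\nu$ have size $O(1)$ and form an $O(p)$-sparse family. Hence the used edges have maximum codegree $O(pn)$, and the unused edges form an $(\eta/2)$-intersecting graph. The wires are pairwise edge-disjoint.

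\emph{Transformers.} By default, the tail of each arc \emph{holds} the part $W^+$ of its wire and the head holds $W^-$. In addition, the node of an edge $e$ holds $R_0\cap\{e\}$. Let $\mathcal B_\nu$ be the family of all centred $k$-graphs on $U_\nu$ that have the same value as the graph held by $\nu$ by default.

Lemma~\ref{lem:trans} gives a graph $T_\nu$, a frame, and an integer $m_\nu$ for $\mathcal B_\nu$. Up to isomorphism there are $O(1)$ possibilities for $(U_\nu,\mathcal B_\nu)$, so we may assume that $|V(T_\nu)|$ and $m_\nu$ are $O(1)$. By Lemmas~\ref{lem:count} and~\ref{lem:greedy}, with anchors $U_\nu$, we can embed all $T_\nu$ edge-disjointly into the unused part of $H-R$ so that their vertex sets form an $O(p)$-sparse family. Let $A$ be the union of the wires and the graphs $T_\nu$. Our list contains $m_\nu$ copies of the frame of each $T_\nu$.

\emph{Absorption.} Given $G$, choose charges that sum to zero. For each $\theta$, Lemma~\ref{lem:flow} gives a set of arcs of $\Gamma_\theta$ in which the outdegree minus the indegree of each node is the coefficient of $\theta$ in its charge. Along these arcs, let the two ends exchange the parts of the wire. This decreases the value held by each node by the value of its charge.

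Now let the node of each edge $e$ hold $G\cap\{e\}$ instead of $R_0\cap\{e\}$. This increases the value it holds by the value of its charge. The charges of the other nodes have value zero. So every node $\nu$ holds a graph $B_\nu\in\mathcal B_\nu$. The graphs $T_\nu\cup B_\nu$ partition $A\cup G$, and each of them decomposes into paths filling its $m_\nu$ frames.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i)}\label{sec:main}

Suppose
\[
1/n\ll1/L\ll1/\ell\ll\eps\ll\mu\ll p\ll\eta,1/k,
\]
and note that $r=\Theta(n^{k-1})$. Put $u=\lceil\eps n\rceil$. In this section, $O_\mu(\cdot)$ may depend on $p$ as well.

\subsection*{Step 1: Reserves}
If $k=3$, let $R_3\subseteq H$ satisfy $\Delta(R_3)\leq pn$ and $\sB(R_3)=\sB(H)$, as in Lemma~\ref{lem:hom}. Otherwise let $R_3=\emptyset$. Put each edge of $H-R_3$ into at most one of $R_1,R_2',R_2''$, independently and with probability $p$ for each. Set
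\[
R_2=R_2'\cup R_2'',\qquad R=R_1\cup R_2\cup R_3,\qquad R_0=R-R_2'.
\]
For each colour $i\in[r]$, form a \emph{reservoir} $Y_i$ by including each vertex independently with probability $\mu$. By Chernoff's inequality, we may assume the following.
\begin{itemize}
\item We have $\Delta(R)\leq5pn$ and $d_{R_2'}(v)=d_{R_2}(v)/2\pm\mu n^{k-1}$ for all $v$.
\item The graph $R_2$ is $(\eta p^2/2)$-intersecting, and $R_1$ is $(\eta p^2\mu/2)$-intersecting in each $Y_i$.
\item Each $Y_i$ has size at most $2\mu n$. Each vertex lies in at most $2\mu r$ reservoirs, and each $k$-set lies in at least $\mu^kr/2$ reservoirs.
\end{itemize}

\subsection*{Step 2: Absorbing vertices}
For each $i$, let $\Gamma_i$ be the multigraph on $Y_i$ given by Lemma~\ref{lem:flow}. By Lemma~\ref{lem:greedy}, we can assign a vertex $z_a\notin Y_i$ to each arc $a$ of $\Gamma_i$ so that these vertices are distinct within each colour, and each vertex is used $O(\mu)n^{k-1}$ times in total. Let $Y_i^+$ consist of $Y_i$ and these vertices.

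For each $y\in Y_i$, choose one $x$-absorber in $R_2$ for each $x\in\{y\}\cup\{z_a\colon a\text{ is incident with }y\}$. These absorbers form the \emph{group} of $y$. By Lemma~\ref{lem:greedy}, we may assume that all absorbers are edge-disjoint, that those of colour $i$ are vertex-disjoint and avoid $Y_i^+$, and that their vertex sets, each together with its vertex $x$, form an $O_p(\mu)$-sparse family. Let $R_2^*$ be the rest of $R_2$. It is $(\eta p^2/4)$-intersecting.

Fix $Y_i^0\subseteq Y_i$ of size $|Y_i|-u$. Let $c_y$ be the outdegree of $y$ in $\Gamma_i$ plus $\one_{Y_i^0}(y)$. We claim that
\begin{equation}\label{eq:vertex}
\parbox{0.85\textwidth}{for every $Y\subseteq Y_i$ of size $|Y_i|-u$, the vertices of $Y\cup(Y_i^+\setminus Y_i)$ can be inserted into distinct absorbers of colour $i$ so that the group of each $y$ receives exactly $c_y$ vertices.}
\end{equation}
Indeed, choose a set of arcs in which outdegree minus indegree equals $\one_Y-\one_{Y_i^0}$. Give $z_a$ to the head of $a$ if $a$ is chosen, and to its tail otherwise. Give each $y\in Y$ to its own group.

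\subsection*{Step 3: Placing the edge absorber}
Centre $H$ arbitrarily. Apply Proposition~\ref{prop:absorber} to $R$ and $R_0$, with $5p$ in place of $p$, to obtain $A$ and a list of frames. Since $A\cup R_0$ decomposes into paths filling the frames, we have $\Delta(A)=O(pn)$.

Colour the frames greedily so that each colour receives $O(pn)$ frames, and the frames of colour $i$ are disjoint from each other, from $Y_i^+$, and from the absorbers of colour $i$. This is possible because disjointness excludes only $O(p)r$ colours for each frame, and there are $O(pn^k)$ frames.

The \emph{units} of colour $i$ are its frames and its groups. Split them into at most $n/\ell$ batches of at most $\ell$ units. For each batch, choose two tuples of vertices not yet used in colour $i$. By Lemma~\ref{lem:greedy}, we may assume that all these tuples form an $O(1/\ell)$-sparse family.

For each batch, list the first tuple, then all frames and absorbers of the batch, and then the second tuple. Connect consecutive items by paths in $H-R-A$ with $k^2$ inner vertices. The anchors of these tasks form an $O(p)$-sparse family. So by Lemma~\ref{lem:greedy}, we can make the connecting paths edge-disjoint, and choose their inner vertices distinct and otherwise unused in their colour. Their edges form a graph $J$ with $\Delta(J)=O(pn)$.

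We call the result for one batch a \emph{strand}. A strand becomes a path once its frames are filled and vertices are inserted as in~\eqref{eq:vertex}. The number of vertices of this path, the \emph{size} of the strand, is already determined and is $O(\ell)$.

\subsection*{Step 4: Covering almost everything}
Let $V_i$ be the set of vertices that lie neither in $Y_i^+$ nor in a strand of colour $i$, and let $r_v$ be the number of colours $i$ with $v\in V_i$. Then $|V_i|\geq(1-O(p))n$ and $r_v\geq(1-O(p))r$. The graph $H'=H-R-A-J$ is $(\eta/2)$-intersecting.

Imagine that the frames are filled using $A\cup R_0$. For each colour $i$ with $v\notin V_i$, the filling paths and connecting paths of colour $i$ have at most $k$ edges at $v$. They have exactly $k$ unless $v$ lies in $Y_i^+$, in an absorber of colour $i$, or in an end tuple of a strand of colour $i$. Therefore
\[
k(r-r_v)=d_{A\cup R_0}(v)+d_J(v)\pm O_p(\mu)n^{k-1}.
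\]
Since $H$ is $kr$-regular and is partitioned into $H'$, $R_2'$, $A\cup R_0$, and $J$, it follows that
\[
kr_v=d_{H'}(v)+\tfrac12d_{R_2^*}(v)\pm O_p(\mu)n^{k-1}.
\]
Give weight $1$ to the edges of $H'$ and weight $1/2$ to those of $R_2^*$. By Lemma~\ref{lem:frac}, we can change the latter weights by $O_p(\mu)\leq1/6$ so that each $v$ has degree exactly $kr_v$.

Apply Proposition~\ref{prop:paths} with $G=H'\cup R_2^*$. We obtain path collections $\mathcal P_i$, sets $X_i$ of uncovered vertices, and a graph $H''\subseteq H'$ of uncovered edges with $\Delta(H'')\leq kn/\ell$.

\subsection*{Step 5: From paths to cycles}
Put $\gamma=\ell^{-1/2}$. Colour each $e\in H''$ with a colour $i$ such that $e\subseteq Y_i$, so that each colour class is a matching with at most $\gamma n$ edges. This can be done greedily: of the at least $\mu^kr/2$ colours available for $e$, only $O(\gamma)r$ are full or already appear on an edge meeting $e$. Order each edge of $H''$ arbitrarily. Next, use Lemma~\ref{lem:greedy} to extend each $x\in X_i$ to a tuple by $k-2$ unused vertices of $Y_i$.

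The \emph{pieces} of colour $i$ are its strands, the paths in $\mathcal P_i$, its edges from $H''$, and the tuples just constructed. There are at most $2\gamma n$ of them, each of size at most $\ell^2$. The end tuples of all pieces form an $\eps$-sparse family. Let $u_i\leq2k\gamma n$ be the number of vertices of $Y_i$ used in this step so far. The sizes of the strands account for $|Y_i^+|-u$ vertices of $Y_i^+$, so the pieces of colour $i$ have total size $n-u+u_i$.

Allocate the pieces to disjoint intervals on the cycles of $F_i$, each followed by $k^2$ empty positions. Fill one cycle at a time, and move on only when no remaining piece fits. If a piece were left over, then fewer than $2\ell^2$ positions would be wasted on each of the at most $n/L$ cycles. This is impossible, because the number of positions needed is at most
\[
n-u+u_i+2k^2\gamma n\leq n-\eps n/2<n-2\ell^2n/L.
\]
So all pieces are allocated, and exactly $u-u_i$ positions are empty.

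Reserve $k-1$ consecutive positions for a \emph{dummy tuple} on each cycle without a piece. Then split each gap of more than $3k^2$ empty positions by further dummy tuples, until every gap has between $k^2$ and $3k^2$ positions. Since $L$ is large, every gap now lies between two different pieces or dummy tuples. Each colour has at most $u$ dummy tuples and at most $u$ gaps.

By Lemma~\ref{lem:greedy}, choose the dummy tuples among the unused vertices of $Y_i$, so that they form an $O_\mu(\eps)$-sparse family. The graph $R_1$ is $(\eta p^2\mu/4)$-intersecting in the unused part of each $Y_i$. So a final application of Lemma~\ref{lem:greedy} closes all gaps by edge-disjoint paths in $R_1$ whose inner vertices are distinct unused vertices of $Y_i$.

Exactly $u$ vertices of $Y_i$ have been used in this step. Insert the rest of $Y_i^+$ into the absorbers by~\eqref{eq:vertex}. Now, however the frames are filled, colour $i$ forms a copy of $F_i$.

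\subsection*{Step 6: Absorbing the remaining edges}
Let $E$ be the set of edges used so far. None of them has been used twice, and $H-R-A\subseteq E\subseteq H-A-R_3$. Let $G=R-E$. Then $H$ is partitioned into $E$, $A$, and $G$, and $R_3\subseteq G$.

Filling the frames using $A\cup R_0$ would give copies $F_i'$ of the $F_i$ in $H$, not necessarily edge-disjoint, whose sum as a multiset is $E+A+R_0$. Both this multiset and $H$ are $kr$-regular. So $G$ and $R_0$ have the same degrees.

If $k=3$, then $H$ and all $F_i'$ are balanced, so their chains lie in $\sB(H)$. Hence $\chi(G)-\chi(R_0)\in\sB(H)=\sB(R_3)$. By Section~\ref{sec:bal}, we can move the centres of the edges of $R_3$ in $G$ so that $\chi(G)=\chi(R_0)$.

In all cases, $\val(G)=\val(R_0)$. By Proposition~\ref{prop:absorber}, the graph $A\cup G$ decomposes into paths filling the frames. This completes a decomposition of $H$ into copies of $F_1,\dots,F_r$.\qed

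\section{Consequences and examples}\label{sec:rest}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
By (i), we may assume that $k=3$. We find a spanning $3$-regular $M\subseteq H$ such that $H-M$ is balanced. Since $H-M$ is then $(\eta/2)$-intersecting and $3(r-1)$-regular, (i) completes the proof.

Suppose $1/n\ll\gamma\ll\eta$, take $R$ from Lemma~\ref{lem:hom}(i), and let $H_1=H-R$. Apply Lemma~\ref{lem:hom}(ii) to $H_1$ and $\chi(H)\in\sZ$ to obtain vertices $x_1,a_1,\dots,x_t,a_t$. Choose further distinct vertices $b_j$ such that $e_j=a_jb_jx_j$ and $f_j=a_jb_jx_{j+1}$ are edges of $H_1$. With centres $a_j$, we have
\[
\sum_j\bigl(\chi(f_j)-\chi(e_j)\bigr)=\sum_j(x_ja_j+a_jx_{j+1})\in\chi(H)+\sB(H).
\]

By Lemmas~\ref{lem:count} and~\ref{lem:connect}, we can greedily extend the $e_j$ to vertex-disjoint cycles of bounded length in $H_1$. The other vertices induce an $(\eta/2)$-intersecting $O(\gamma)$-almost regular subgraph of $H_1$, which has a Hamilton cycle by Theorem~\ref{thm:JKS}. Together these cycles form a cycle factor $M_0$ that contains every $e_j$ and no $f_j$.

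Replace the $e_j$ by the $f_j$ to obtain $M$. Both families are perfect matchings of the same vertex set, so $M$ is $3$-regular. As $\chi(M_0)\in\sB(H)$, we have $\chi(M)\in\chi(H)+\sB(H)$. Therefore $\chi(H-M)\in\sB(H)=\sB(R)\subseteq\sB(H-M)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirac}]
The $k$-graph $H$ is $2\eps$-intersecting. By Theorem~\ref{thm:main}, it suffices to show that $H$ is balanced if $k=3$ and $\delta(H)>2(n-3)/3$.

If $xyz\notin H$, then the neighbourhoods of $xy$, $yz$, and $zx$ lie in $V\setminus\{x,y,z\}$, so they share a vertex $w$. The triangle $xy+yz+zx$ is then the sum of three triangles through $w$, and it lies in $\sB(H)$. Hence $\sB(H)=\sZ$, which contains $\chi(H)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost}]
Let $d'$ be the least multiple of $k$ with $d'\geq(1-C\rho/2)d$. Give each edge weight $1-C\rho/2$. By Lemma~\ref{lem:frac}, changes of size $O(\rho)$ make all degrees equal to $d'$. If $C$ is large, then all weights lie in $[1/4,1-C\rho/4]$.

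Keep each edge independently with probability equal to its weight. With high probability, the resulting graph $G'$ is $(\eta/20)$-intersecting, has degrees $d'+o(n^{k-1})$, and satisfies the first hypothesis of Lemma~\ref{lem:round} in $H$ with $\alpha=\Omega(\rho)$. That lemma gives an $(\eta/30)$-intersecting $d'$-regular spanning subgraph of $H$. Apply Theorem~\ref{thm:main}(ii) to it, after padding the list with Hamilton cycles.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) Fix $v\in V$ and $A\subseteq V-v$ with $|A|=\lfloor n/2\rfloor$. Take all $k$-sets that contain $v$ and have an even number of vertices in $A$. Delete at most $k$ of them to obtain a graph $J$ such that $k$ divides $|J|$ but does not divide the number of edges of $J$ avoiding $A$.

Apply Lemma~\ref{lem:round} to a random $k$-graph of density $1/2$ inside the complete $k$-graph on $V-v$, with target degrees $|J|-d_J(x)$. These are $(1/2+o(1))\binom{n-1}{k-1}$ and sum to $(n-k)|J|$. Adding $J$ gives a $|J|$-regular $k$-graph $H$ with $\delta(H)\geq(1/2-\eps)n$.

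A cycle through $v$ has $k$ edges at $v$, and consecutive ones differ in one vertex. By parity, they all have the same number of vertices in $A$. So a decomposition into cycles would split the edges of $J$ avoiding $A$ into sets of size $k$, which is impossible.

(ii) Let $p_0=0$, let $p_j=0.9$ for $1\leq j\leq k/2$, and let $p_j=t$ for $j>k/2$. Consider
\[
\Phi(a,t)=\sum_{j=0}^k\binom kja^j(1-a)^{k-j}p_j(j-ka).
\]
We have $2^k\Phi(1/2,0.9)=0.45k>0$. As $k\geq4$, the terms $j\in\{k-1,k\}$ give $2^k\Phi(1/2,0.55)\leq0.45k-0.35\cdot3k/2<0$. By continuity, $\Phi(a,t)=0$ for some $0<a<1/2$ and $t\in[0.55,0.9]$.

Let $\gamma>0$ be small, and partition $V$ into $A,B,C$ with $|A|=\lfloor an\rfloor$ and $|C|=\lfloor\gamma n\rfloor$. Let $G$ consist of the $k$-sets that meet $A$ and have at most $k-2$ vertices in $C$. Keep each $e\in G$ independently with probability $p_{|e\cap A|}$. The equation $\Phi(a,t)=0$ says that vertices inside and outside $A$ have the same expected degree, up to $O(\gamma)n^{k-1}$.

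Greedily choose a family $I$ of $\Omega_\gamma(n^{k-1})$ $k$-subsets of $C$, no two of which share $k-1$ vertices. The hypothesis of Lemma~\ref{lem:round} holds with high probability, as one sees from the sets $S\subseteq A$. So there is $G''\subseteq G$ such that $H^*=G''\cup I$ is $d$-regular for some multiple $d$ of $k$, and every $(k-1)$-set meeting $A$ has at least $0.54n$ neighbours in $G''$.

Let $H$ consist of $H^*$ and all $k$-subsets of $B\cup C$ that meet $B$. Then $\reg_k(H)\geq d$ and $\delta(H)\geq\min\{0.54n,|B|-k\}$. This is at least $(1/2+\eps)n$ for small $\gamma$ and $\eps$.

Give the vertices of $A$, $B$, and $C$ the weights $k^2$, $-k$, and $1$, respectively, and let $y$ be their total. The weight of an edge is the sum of the weights of its vertices. Edges of $H^*$ have weight at least $1$, and all other edges of $H$ have weight at most $-1$. A spanning $d'$-regular subgraph has total weight $d'y$. Applying this to $H^*$ shows that $0<y\leq k^2n$.

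Let $F$ be a union of $r$ edge-disjoint cycle factors in $H$. For each $e\in I$, either $e\notin F$, or $F$ contains another edge sharing $k-1$ vertices with $e$. Such an edge lies outside $H^*$ and determines $e$. Hence $kry\leq dy-|I|$, and $r\leq d/k-\Omega_\gamma(n^{k-2})$.
\end{proof}

\section{Concluding remarks}

We have made no attempt to optimise $L$. In particular, our results do not cover the short cycles that Fan and Lu~\cite{FL} handle in almost complete $k$-graphs. It would be interesting to determine the codegree threshold for decompositions into cycle factors of each given girth.

For $k$-graphs with $\delta(H)\geq(1/2+\eps)n$ that are not regular, the largest possible gap between $\reg_k(H)/k$ and the number of edge-disjoint Hamilton cycles remains unknown. It is $o(n^{k-1})$ by~\cite{JKS}, and for $k\geq4$ and small $\eps$ it is at least of order $n^{k-2}$ by Proposition~\ref{prop:sharp}.

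Finally, our method does not address the question from~\cite{JKS} about minimum $(k-2)$-degree $(5/9+o(1))\binom n2$. Under that condition two $(k-1)$-sets need not have a common neighbour, so Lemma~\ref{lem:orient} would have to be replaced.

\end{document}
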